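\documentclass[letterpaper, DIV=13]{scrartcl}
\usepackage{amssymb, amsthm, mathtools, bbm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Sachdev--Ye--Kitaev Models \\ with Competing Saddle Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\minisec{Abstract}
We determine the limiting free energy of Sachdev--Ye--Kitaev (SYK) models with finitely many flavors and a polynomial mean-field term, at every temperature. This class contains the complex SYK model at any chemical potential and the Maldacena--Qi model. Its Schwinger--Dyson equations can have several solutions, so arguments based on uniqueness do not apply. We show that, after a vanishing broadening of the spectrum, the solution of lowest free energy is the correct one. For the complex model and for all nondegenerate couplings no broadening is needed. For the complex model we also obtain the free energy at fixed filling and prove the predicted first-order phase transition.

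\section{Introduction}\label{sec:intro}

The SYK model \cite{SY93,Ki15,MS16} describes fermions with random all-to-all interactions. It is a standard model for strange metals and for nearly extremal black holes. Many of its applications need more than one Majorana fermion per site. The complex SYK model \cite{Sa15,GKST20} has a conserved charge, and at fixed particle number it is the unitary version of the two-body random ensemble of nuclear physics \cite{FW70,BF71}. The Maldacena--Qi model \cite{MQ18} couples two SYK systems and describes a traversable wormhole. For both, numerical work finds coexisting solutions of the Schwinger--Dyson equations. One then keeps the solution of lowest free energy, which leads to first-order phase transitions \cite{AFS18,MQ18}.

The rigorous theory of the free energy concerns a single flavor. Gamarnik, Pernice, Schmidhuber and Zlokapa \cite{GPSZ26} proved convergence at high temperature. He \cite{He26} established the Schwinger--Dyson formula at all temperatures, and Schmidhuber and Zlokapa \cite{SZ26} developed a quantitative cavity method for the same model. With one flavor the physical solution is unique, and this identifies the limit. With several flavors, knowing that limit points solve the equations does not even give convergence. There is also no Laplace principle to appeal to, since the underlying integral is oscillatory and the solutions are saddle points of the action. To our knowledge, the existence of the limit at low temperature, the selection rule and the phase transition have all remained unproved. We address these questions here.

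Our upper bound builds on the method which Manai \cite{Ma25} introduced for quantum mean-field spins in a random field, following \cite{STT20}. A small random perturbation selects one phase and forces non-commuting macroscopic observables to concentrate. We apply it to the bilinears of an enlarged system. As in \cite{He26}, auxiliary fermions turn this into a factorization at unequal times, and a cavity step then bounds the pressure by the action of \emph{some} solution. The quadratic penalties of \cite{Ma25} later give access to fixed filling. The main new step is to show that \emph{every} solution gives a lower bound. Product trial states, which suffice in \cite{Ma25}, do not see the SYK interaction at all. We start instead from independent sites coupled to baths, and replace the baths by the interaction slowly and in real time. An explicit compensating bath keeps the system on the chosen solution, whether or not it is stable, and the second law gives the bound.

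We now define the models. Fix a number of flavors $d\ge1$ and an even $q\ge4$. Let $\psi_j^a$, $1\le j\le N$, $1\le a\le d$, be self-adjoint with $\{\psi_j^a,\psi_k^b\}=2\delta_{jk}\delta_{ab}$. We write $\tr$ for the normalized trace of a Clifford algebra and $\Tr$ for the ordinary matrix trace. Let $J=(J_{\mathbf a})$, $\mathbf a\in\{1,\dots,d\}^q$, be a centered real Gaussian tensor. We assume that its covariance $Q_{\mathbf a\mathbf b}=\E J_{\mathbf a}J_{\mathbf b}$ is invariant under simultaneous permutations of the entries of $\mathbf a$ and $\mathbf b$. With independent copies $J_I$ for $I=\{j_1<\dots<j_q\}$, put
\begin{equation}\label{eq:HJ}
H_J:=\kappa_N\sum_{I,\mathbf a}J_{I,\mathbf a}\Psi_I^{\mathbf a},\qquad
\Psi_I^{\mathbf a}:=i^{q/2}\psi_{j_1}^{a_1}\cdots\psi_{j_q}^{a_q},\qquad
\kappa_N^2:=\frac{(q-1)!}{4N^{q-1}}.
\end{equation}
The role of the magnetization is played by $\bM:=\frac1N\sum_j\bs_j$, where $\bs_j:=(i\psi_j^a\psi_j^b)_{a<b}$. For a real polynomial $V$, evaluated in Weyl order, the Hamiltonian and the pressure are
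\begin{equation}
H_N:=H_J+NV(\bM),\qquad p_N:=\frac1N\log\tr e^{H_N}.
\end{equation}
The temperature and the usual minus sign are absorbed in $Q$ and $V$. The couplings enter the limit through the following polynomial on $d\times d$ matrices and its gradient:
\[
\xi(X):=\frac1q\sum_{\mathbf a,\mathbf b}Q_{\mathbf a\mathbf b}\prod_{l=1}^qX_{a_lb_l},\qquad \xi'(X)_{ab}:=\frac{\partial\xi}{\partial X_{ab}}.
\]

The case $d=1$ is the Majorana SYK model. The Maldacena--Qi model has $d=2$, a linear $V$, and only two nonzero couplings $J_{1\dots1}=(-1)^{q/2}J_{2\dots2}$. For the complex model, let $r=q/2$, $c_j=(\psi_j^1+i\psi_j^2)/2$ and $c_A=\prod_{j\in A}c_j$. Its Hamiltonian is
\begin{equation}\label{eq:complex}
H^{c}:=\sum_{|A|=|B|=r}J_{AB}\,c_A^*c_B,\qquad (J_{AB})\text{ a GUE matrix},\quad \E|J_{AB}|^2=\beta^2\,\frac{r!(r-1)!}{N^{q-1}},
\end{equation}
and it commutes with $\mathcal N=\sum_jc_j^*c_j$. Up to negligible terms, $H^c$ has the form \eqref{eq:HJ}; see Section~\ref{sec:complex}.

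To state the results we need the class of physical two-point functions. A \emph{kernel} is a function
\begin{equation}\label{eq:kernel}
\Sigma(z)=\int_\rr\frac{2e^{z\omega}}{1+e^\omega}\,\sigma(d\omega),\qquad 0\le\operatorname{Re}z\le1,
\end{equation}
whose \emph{spectral measure} $\sigma$ is finite, takes positive semidefinite $d\times d$ values and satisfies $\sigma(-E)=\sigma(E)^T$. Let $\cC$ be the cone of kernels and $S_\sigma(\zeta):=\int(\zeta-\omega)^{-1}\sigma(d\omega)$. For a real vector $h=(h^{ab})_{a<b}$, let $A_h$ be the antisymmetric matrix with entries $2ih^{ab}$ for $a<b$. We define $G=\cG(h,\Sigma)$ as the kernel whose spectral measure $\nu$ solves Dyson's equation
\begin{equation}\label{eq:dyson}
S_\nu(\zeta)=\big(\zeta-A_h-S_\sigma(\zeta)\big)^{-1},\qquad\operatorname{Im}\zeta>0,
\end{equation}
and we put $m:=(iG_{ab}(0))_{a<b}$. With $\omega_n=(2n+1)\pi$, the \emph{action} of $(h,\Sigma)$ is
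\begin{align}
\cA_V(h,\Sigma)&:=V(m)-h\cdot m+\Lambda(h,\Sigma)-\frac{q-1}8\int_0^1\xi(G(\tau))\,d\tau,\label{eq:action}\\
\Lambda(h,\Sigma)&:=\sum_{n\ge0}\log\Big|\det\Big(\one-\frac{A_h+S_\sigma(i\omega_n)}{i\omega_n}\Big)\Big|.\nonumber
\end{align}
Finally, let $w(\omega)=(1+\omega^2)^{-1}$ and let $W$ be the kernel with spectral density $w\one$. For $\eta\ge0$, we denote by $\cS_\eta$ the set of pairs $(h,\Sigma)$ with $\Sigma\in\cC$ and
\begin{equation}\label{eq:SD}
\Sigma=\xi'(G)+\eta W,\qquad h=\nabla V(m).
\end{equation}
For $\eta=0$ these are the Schwinger--Dyson equations.

\begin{theorem}\label{thm:main}
For all $d,q,Q,V$ as above, $p_N$ converges almost surely and in $L^1$ to
\begin{equation}\label{eq:main}
p(Q,V)=\lim_{\eta\downarrow0}\,\max_{\cS_\eta}\cA_V .
\end{equation}
More precisely, $0\le\max_{\cS_\eta}\cA_V-p(Q,V)\le d\sqrt\eta$ for $0<\eta\le1$. The annealed pressure has the same limit, and $p(Q,V)$ is the action of an element of $\cS_0$.
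\end{theorem}

\begin{theorem}\label{thm:zero}
If $Q$ is positive definite, or is the covariance of the complex SYK model, then $p(Q,V)=\max_{\cS_0}\cA_V$.
\end{theorem}

For the complex model the equations are scalar. Write $\hat g(n)=\int_0^1e^{-i\omega_n\tau}g(\tau)d\tau$. We call $(\mu,g)$ a \emph{solution} if $g(\tau)=\int e^{\tau\omega}(1+e^\omega)^{-1}\nu(d\omega)$ for a probability measure $\nu$ and, for all $n\in\mathbb Z$,
\[
\hat g(n)=\frac1{i\omega_n-\mu-\hat s(n)},\qquad s(\tau):=\beta^2g(\tau)^rg(1-\tau)^{r-1}.
\]
Its filling is $g(1)$ and its action is
\[
\mathfrak a(\mu,g):=2\sum_{n\ge0}\log\Big|1-\frac{\mu+\hat s(n)}{i\omega_n}\Big|-\frac{q-1}q\int_0^1s(\tau)g(1-\tau)\,d\tau .
\]

\begin{theorem}\label{thm:complex}
Let $q\ge4$ be even and $\beta>0$. The following limits hold almost surely.
\begin{enumerate}
\item For every $\mu\in\rr$, $\frac1N\log\tr e^{H^c+\mu(\mathcal N-N/2)}\to p(\mu):=\max\{\mathfrak a(\mu,g):(\mu,g)\text{ is a solution}\}$.
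\item If $k_N/N\to\rho\in(0,1)$, then $\frac1N\log\tr\big(\one_{\mathcal N=k_N}e^{H^c}\big)$ converges to the maximum of $\mathfrak a(\mu,g)-\mu(\rho-\frac12)$ over all solutions with filling $\rho$.
\item There are $C_q>0$ and $\rho_q\in(0,\frac12)$, depending only on $q$, with the following property. If $\beta>C_q/\rho_q$, then $p$ fails to be differentiable at $\pm\mu_c$ for some $\mu_c>0$. At $-\mu_c$ the filling $\frac12+p'(\mu)$ jumps from at most $C_q/\beta$ to at least $\rho_q$, and two distinct solutions attain the maximum.
\end{enumerate}
\end{theorem}

Section~\ref{sec:bath} collects tools, Section~\ref{sec:proof} proves Theorem~\ref{thm:main}, and Section~\ref{sec:complex} proves the other two theorems. Some comments on the statements are in order.
\begin{enumerate}
\item For $Q=0$ and $\Sigma=0$ the action is $V(m)-\Lambda^*(m)$, with $\Lambda^*$ the Legendre transform of $\Lambda(\cdot,0)$. This is the form found in \cite{Ma25}. For $d=1$ we recover the fixed-$q$ result of \cite{He26}.
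\item The pressure and the largest eigenvalue of $H_N/N$ differ by at most a constant depending on $d$. Letting the temperature tend to zero, we see that the ground state energy per site converges as well. The same holds for the complex model at each fixed filling.
\item For other degenerate covariances, including the Maldacena--Qi model, the limit is determined by \eqref{eq:main}. We do not prove that $\eta$ may be set to zero inside the maximum in those cases, and we make no claim about their phase diagrams.
\end{enumerate}

\section{Kernels, Baths and Ordered Averages}\label{sec:bath}

The lemmas of this section are standard, and their proofs are in the appendix. We equip $\cC$ with the supremum norm on $[0,1]$ and write $X\cdot Y=\sum_{a,b}X_{ab}Y_{ab}$ for matrices. Every kernel satisfies $\Sigma(1-z)=\Sigma(z)^T$.

\begin{lemma}\label{lem:kernel}
The cone $\cC$ is closed and $\xi'(\cC)\subset\cC$. Convergence in $\cC$ is equivalent to weak convergence of the spectral measures, and implies locally uniform convergence on the closed strip. The maps $\cG$ and $\Lambda$ are continuous, and in \eqref{eq:dyson} we have $\nu(\rr)=\one$ and $\int\omega^2\nu(d\omega)=A_h^2+\sigma(\rr)$. The set $\{(\eta,h,\Sigma):0\le\eta\le1,\ (h,\Sigma)\in\cS_\eta\}$ is compact.
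\end{lemma}

A \emph{bath} has finitely many frequencies $\omega>0$, and for each of them a vector $f_\omega=(f_\omega^a)_{a\le d}$ of new fermionic annihilation operators. Given $d\times d$ matrices $L_\omega$ and $D_\omega=D_\omega^*$, we set
\[
B=\sum_\omega\omega f_\omega^*f_\omega+\text{const},\quad D=\sum_\omega f_\omega^*D_\omega f_\omega,\quad \chi^a=\sqrt2\sum_\omega(L_\omega f_\omega)^a+\text{h.c.},\quad\Gamma=\frac i2\sum_a\psi^a\chi^a .
\]
The bath evolves with $B$, is prepared in the state $e^{B+D}$, and is attached to a site by $\Gamma$. The constant is fixed by $\tr e^{B+D}=1$. We call the bath \emph{thermal} if $D=0$. Its two-point function is $\Sigma_{ab}(z)=\tr(e^{B+D}e^{-zB}\chi^ae^{zB}\chi^b)=\int e^{z\omega}\vartheta_{ab}(d\omega)$, where
\begin{equation}\label{eq:theta}
\vartheta(\{\omega\})=2L_\omega(1+e^{\omega+D_\omega})^{-1}L_\omega^*,\qquad\vartheta(\{-\omega\})^T=2L_\omega(1+e^{-\omega-D_\omega})^{-1}L_\omega^*.
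\end{equation}
Since $(\chi^a)^2=\Sigma_{aa}(0)$, we have $\|\Gamma\|\le\frac12\sqrt{d\Tr\Sigma(0)}$, whatever the number of modes.

\begin{lemma}\label{lem:bath}
\begin{enumerate}
\item The two-point functions of thermal baths are dense in $\cC$. For a thermal bath with two-point function $\Sigma$, the one-site Hamiltonian $K=h\cdot\bs+B+\Gamma$ has $\log\tr e^K=\Lambda(h,\Sigma)$, and the two-point function of $\psi$ in its Gibbs state is $\cG(h,\Sigma)$.
\item Positive definite matrices $\vartheta(\{\pm\omega\})$ with $e^{\omega-\delta}\vartheta(\{\omega\})\le\vartheta(\{-\omega\})^T\le e^{\omega+\delta}\vartheta(\{\omega\})$ can be written in the form \eqref{eq:theta} with $\|D_\omega\|\le\delta$.
\end{enumerate}
\end{lemma}

We use two contours. The first is the interval $[0,1]$. The second runs from $-iT$ up to $0$, back down to $-iT$, and then to $1-iT$. The Hamiltonian $K(z)$ is even and self-adjoint. It is constant on the horizontal leg and has the same value at $z=it$ on both vertical legs. Let $U(z,z')$ solve $\partial_zU=K(z)U$ along the contour, with $U(z',z')=\one$. For points listed from latest to earliest, the \emph{ordered average} is
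\[
\langle\phi_1(z_1)\cdots\phi_k(z_k)\rangle:=\frac{\E\tr\big[U(z_{\rm end},z_1)\phi_1U(z_1,z_2)\cdots\phi_kU(z_k,z_{\rm start})\big]}{\E\tr U(z_{\rm end},z_{\rm start})}.
\]
Coinciding points carry a specified order. Other listings are defined by letting odd operators anticommute inside the bracket. H\"older's inequality for the trace $\E\tr$ bounds every ordered average by $\prod_l\|\phi_l\|$. A two-point function is read on the contour as $\Sigma(z,z')=\Sigma(z-z')$ if $z$ is later than $z'$, and as $-\Sigma(z'-z)^T$ otherwise.

\begin{lemma}\label{lem:wick}
Suppose a bath enters $K(z)$ only through $B+\lambda(z)\Gamma$, with $B+D$ in place of $B$ on the horizontal leg. If $\phi$ is linear in its modes and the product $\cO$ contains none of them, then
\begin{equation}\label{eq:wick}
\langle\phi(z)\,\cO\rangle=-\frac i2\sum_b\int\lambda(z')\,\langle\phi(z)\chi^b(z')\rangle_{\lambda=0}\,\langle\psi^b(z')\,\cO\rangle\,dz'.
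\end{equation}
For one site with field $h$ and several baths, put $\Theta(z,z')=\sum_\ell\lambda_\ell(z)\lambda_\ell(z')\Sigma_\ell(z,z')$, where non-thermal baths are decoupled on the horizontal leg. The ordered two-point functions of $\psi$ in two such systems with the same $h$ satisfy
\begin{equation}\label{eq:resolvent}
G(z,z')-\tilde G(z,z')=\frac14\iint G(z,u)\,(\Theta-\tilde\Theta)(u,u')\,\tilde G(u',z')\,du\,du'.
\end{equation}
\end{lemma}

The interaction has a similar structure. The terms of $H_J$ containing site $j$ can be written as $\frac i2\sum_a\psi_j^a\hat\chi_j^a$. Inside an ordered average, contracting the couplings in $\hat\chi_j^a(z)\hat\chi_j^b(z')$ gives
\begin{equation}\label{eq:contract}
\hat\Xi_{ab}(z,z'):=4\kappa_N^2\sum_{\substack{j_2<\dots<j_q\\ j_l\ne j}}\ \sum_{\substack{\mathbf a,\mathbf b\\ a_1=a,\,b_1=b}}Q_{\mathbf a\mathbf b}\prod_{l=2}^q\psi_{j_l}^{a_l}(z)\psi_{j_l}^{b_l}(z'),
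\end{equation}
because the powers of $i$ cancel the reordering signs. If each pair of fields is replaced by $G_{a_lb_l}(z,z')$, this becomes $\xi'(G(z,z'))_{ab}+O(1/N)$. In the same way, the contraction of $H_J(z)H_J(z')$ becomes $\frac N4\xi(G(z,z'))+O(1)$. If $K(z)$ contains $\lambda(z)H_J$ and $\cO$ is a product of fields, Gaussian integration by parts gives the analogue of \eqref{eq:wick},
\begin{equation}\label{eq:ibp}
\langle\hat\chi_j^a(z)\,\cO\rangle=-\frac i2\sum_b\int\lambda(z')\,\langle\hat\Xi_{ab}(z,z')\,\psi_j^b(z')\,\cO\rangle\,dz'.
\end{equation}

The last lemma lets us pass between quenched and annealed averages; compare \cite{ACKK25,He26}.

\begin{lemma}\label{lem:self}
We have $\mathbb P(N|p_N-\E p_N|>x)\le2e^{-x^2/C}$ and $0\le\log\E\tr e^{H_N}-N\E p_N\le C$. Moreover, if $g_k$ are independent standard Gaussians, independent of $H$, and $A_k$ are deterministic and self-adjoint, then
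\begin{equation}\label{eq:add}
0\le\log\E\tr e^{H+\sum_kg_kA_k}-\log\E\tr e^H\le\tfrac12\textstyle\sum_k\|A_k\|^2 .
\end{equation}
\end{lemma}

\section{Proof of Theorem~\ref{thm:main} via Slow Driving and a Cavity Step}\label{sec:proof}

The lower bound is proved in Section~\ref{sec:lower}. Section~\ref{sec:fluc} provides the concentration needed for the upper bound in Section~\ref{sec:upper}, and Section~\ref{sec:con} combines the two.

\subsection{Lower Bound by the Second Law}\label{sec:lower}

Call a kernel \emph{regular} if its spectral density is $\eta w\one$, with $\eta>0$, plus a smooth, compactly supported, positive semidefinite function. The following bound does not require $h=\nabla V(m)$.

\begin{proposition}\label{prop:lower}
Let $\Sigma\in\cC$ and $G=\cG(h,\Sigma)$, and suppose that $R:=\Sigma-\xi'(G)$ is regular. Then
\begin{equation}\label{eq:lower}
\liminf_{N\to\infty}\E p_N\ge\cA_V(h,\Sigma)-\tfrac12\sqrt{d\Tr R(0)}.
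\end{equation}
\end{proposition}

We first pass to an analytic spectral density. The proof of this step is in the appendix.

\begin{lemma}\label{lem:smooth}
In the setting of Proposition~\ref{prop:lower} there are kernels $\Sigma_n\to\Sigma$ with the following properties, where $G_n=\cG(h,\Sigma_n)$.
\begin{enumerate}
\item The spectral density of $\Sigma_n$ is entire, with $\|\sigma_n(\omega+iy)\|\le C_nw(\omega)$ for $|y|\le2$.
\item The function $t\mapsto G_n(it)$ is square integrable.
\item $\Sigma_n-\xi'(G_n)$ is a kernel with spectral density at least $cw\one$, for some $c>0$.
\end{enumerate}
\end{lemma}

The right side of \eqref{eq:lower} is continuous in $\Sigma$. From now on we therefore assume that $\Sigma$ has these three properties, in place of regularity of $R$. Constants may depend on $\Sigma$. Shifting the line of integration in \eqref{eq:kernel} gives
\begin{equation}\label{eq:decay}
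\|\Sigma(\tau+it)\|\le Ce^{-|t|},\qquad0\le\tau\le1 .
\end{equation}

Fix a small $\eps>0$. For $t\le0$, we will switch off a bath with the profile $\lambda_1$ and switch on the interaction with the profile $\lambda$, where
\[
\lambda_1(t):=-\tanh(\eps t),\qquad\lambda(t):=1/\cosh(\eps t).
\]
The reason for this choice is the identity
\begin{equation}\label{eq:soliton}
\lambda_1(t)\lambda_1(t')+\lambda(t)\lambda(t')\cosh(\eps(t-t'))=1 .
\end{equation}
It shows that a site will keep seeing the kernel $\Sigma$ if we add a second bath with profile $\lambda$ and two-point function
\[
R_\eps(it):=\cosh(\eps t)\Sigma(it)-\xi'(G(it)).
\]
Such a bath exists and is almost thermal.

\begin{lemma}\label{lem:comp}
For small $\eps$, the function $t\mapsto R_\eps(it)$ is a locally uniform limit of two-point functions of baths with $\max_\omega\|D_\omega\|\le C\eps^2$.
\end{lemma}

\begin{proof}
Put $u(\omega)=2\sigma(\omega)/(1+e^\omega)$ and write $R(it)=\int e^{it\omega}\vartheta_0(\omega)d\omega$. Then $R_\eps(it)=\int e^{it\omega}\vartheta_\eps(\omega)d\omega$ with the Hermitian density
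\[
\vartheta_\eps(\omega)=\vartheta_0(\omega)+\tfrac12u(\omega+i\eps)+\tfrac12u(\omega-i\eps)-u(\omega).
\]
For $|y|\le2$ we have $\|u(\omega+iy)\|\le Cw(\omega)/(1+e^\omega)$, while $\vartheta_0(\omega)\ge cw(\omega)\one/(1+e^\omega)$. Cauchy's estimate for $u''$ therefore gives $(1-C\eps^2)\vartheta_0\le\vartheta_\eps\le(1+C\eps^2)\vartheta_0$. Since $\vartheta_0(-\omega)^T=e^\omega\vartheta_0(\omega)$, it follows that
\[
e^{\omega-C\eps^2}\vartheta_\eps(\omega)\le\vartheta_\eps(-\omega)^T\le e^{\omega+C\eps^2}\vartheta_\eps(\omega).
\]
Cut a long interval $(0,\Omega]$ into cells of length at most $\eps^2$. Move the mass of each cell and of its mirror image to their midpoints, and apply Lemma~\ref{lem:bath}. These atomic measures converge weakly to $\vartheta_\eps$ as the mesh tends to zero and $\Omega\to\infty$.
\end{proof}

We now take the second contour with $T=N$ and choose three baths, depending on $N$. Their two-point functions $\Sigma_1,\Sigma_2,\Sigma_3$ approximate $\Sigma$, $R_\eps$ and $\xi'(G)$. Baths 1 and 3 are thermal, and bath 2 comes from Lemma~\ref{lem:comp}. We require all errors to be $o(T^{-2})$ uniformly on the contour (for bath 2, on the vertical legs), and likewise for $\cG(h,\Sigma_1)-G$. Every site receives its own copies of baths 1 and 2. The Hamiltonians on the horizontal and vertical legs are
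\begin{align*}
K_{\rm in}&=\sum_j\big[h\cdot\bs+B_1+\Gamma_1+B_2+D\big]_j,\\
K_t&=\sum_j\big[h\cdot\bs+B_1+\lambda_1(t)\Gamma_1+B_2+\lambda(t)\Gamma_2\big]_j+\lambda(t)H_J .
\end{align*}
Thus the system starts at time $-T$ in the Gibbs state of $K_{\rm in}$ and evolves unitarily. We write $\langle\cdot\rangle_t$ for averages at time $t$.

In the \emph{reference system}, $H_J$ is replaced by the couplings $\Gamma_3$ of each site to its own copy of bath 3. Its sites are independent. Denote its averages by $\langle\cdot\rangle^\circ$ and its two-point function by $G^\circ$. We compare it with a site coupled only to bath 1, with strength $1$ on the whole contour. Up to $o(T^{-2})$, the two functions $\Theta$ agree when both arguments are horizontal, and by \eqref{eq:soliton} also when both are vertical. By \eqref{eq:decay}, mixed arguments contribute at most $C\int_{-T}^0(1-\lambda_1(t))e^{-(t+T)}dt=o(1)$ to their $L^1$ distance. Hence \eqref{eq:resolvent} gives, uniformly on the contour as $N\to\infty$,
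\begin{equation}\label{eq:ref}
G^\circ-G\to0,\qquad\Sigma_3-\xi'(G^\circ)\to0 .
\end{equation}
In other words, the reference system asymptotically solves the Kadanoff--Baym equations of the driven model, as used for SYK in \cite{EKSS17}. These equations are causal, and so the true system has to follow it. We prove this by the usual iteration of a mean-field hierarchy \cite{Sp80}.

\begin{lemma}\label{lem:dyn}
Let a \emph{field} be a real linear combination, of norm one, of the Majorana operators of one site and its baths 1 and 2. Let $\delta_k(t)$ be the supremum of $|\langle\cO\rangle-\langle\cO\rangle^\circ|$ over products of at most $k$ fields, placed on the vertical legs at times at most $t$. For fixed $k$ and $\eps$, we have $\delta_k(0)\to0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Let $\cO$ consist of fields $\phi_l$ at times $t_l\le t$, and let $t_0\le s\le t$. Whenever $t_l>s$, move $\phi_l$ down to time $s$ and replace it by $\phi_{l,s}=U_0(t_l,s)^*\phi_lU_0(t_l,s)$. Here $U_0$ is the unitary evolution generated by $K_t-\lambda(t)H_J$. This Hamiltonian is quadratic and on-site, so $\phi_{l,s}$ is again a field. Keeping the order of the operators, we obtain an ordered product $\cO_s$ with $\cO_t=\cO$.

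The derivative of $\langle\cO_s\rangle$ is $i\lambda(s)$ times a sum of at most $k$ terms. In each of them, one field $\phi_{l,s}$, say at site $j$, is replaced by
\[
[\phi_{l,s},H_J]=\frac i2\sum_a\{\phi_{l,s},\psi_j^a\}\,\hat\chi_j^a .
\]
The anticommutators are scalars bounded by $2$. The derivative of $\langle\cO_s\rangle^\circ$ is the same expression, with the field $\chi^a$ of bath 3 in place of $\hat\chi_j^a$. Apply \eqref{eq:ibp} to the first and \eqref{eq:wick} to the second. No operator is placed above time $s$, so that part of the contour cancels. The remaining weight $|\lambda(z')dz'|$ has mass at most $\pi/\eps$.

The right side of \eqref{eq:ibp} is a combination, with bounded total weight, of averages of at most $k+2q$ fields. Replacing $\langle\cdot\rangle$ by $\langle\cdot\rangle^\circ$ there costs at most $C_\eps\delta_{k+2q}(s)$. After this replacement, the terms of \eqref{eq:contract} which share a site with $\cO$ contribute $O(k/N)$. The other terms factorize and produce $\xi'(G^\circ)$. By \eqref{eq:ref}, the result agrees with \eqref{eq:wick} up to $o(1)$. Thus, uniformly in $t_0\le t$,
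\[
\delta_k(t)\le\delta_k(t_0)+C_\eps k\int_{t_0}^t\lambda(s)\,\delta_{k+2q}(s)\,ds+o(1),
\]
with $C_\eps$ independent of $k$ and $N$. Suppose that $\delta_k(t_0)\to0$ for all $k$ and that $C_\eps\int_{t_0}^t\lambda\le1/(4q)$. Iterating $n$ times and using $\delta_k\le2$ gives
\[
\limsup_{N\to\infty}\delta_k(t)\le\frac2{n!\,(4q)^n}\prod_{l=0}^{n-1}(k+2ql),
\]
which tends to zero as $n\to\infty$. The interval $[-T,0]$ is covered by a number of such intervals that does not depend on $N$, and $\delta_k(-T)=0$. This proves the claim.
\end{proof}

It remains to compute the work done during the protocol. That the work bounds the change of free energy is a familiar form of the second law \cite{PW78}.

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
The Hamiltonian $H_N+\sum_j[B_1+B_2+D]_j$ has pressure $p_N$. For each $J$, we use the state at time $0$ as a trial state in its Gibbs variational principle. By unitarity, the entropy of this state is $N\Lambda(h,\Sigma_1)-\langle K_{\rm in}\rangle_{-T}$. Furthermore, $\frac d{dt}\langle K_t\rangle_t=\langle\dot K_t\rangle_t$, $\lambda_1(0)=0$ and $\lambda(0)=1$. Switching from $K_{\rm in}$ to $K_{-T}+\sum_jD_j$ changes the mean energy per site by $(\lambda_1(-T)-1)\langle\Gamma_1\rangle_{-T}=o(1)$. Therefore
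\begin{equation}\label{eq:second}
\E p_N\ge\Lambda(h,\Sigma_1)+\langle V(\bM)-h\cdot\bM-\Gamma_2\rangle_0+\langle D\rangle_0-\langle D\rangle_{-T}+\mathcal W_N-o(1),
\end{equation}
where one-site operators refer to the first site and
\[
\mathcal W_N=\int_{-T}^0\Big(\dot\lambda_1(t)\langle\Gamma_1\rangle_t+\dot\lambda(t)\langle\Gamma_2+N^{-1}H_J\rangle_t\Big)dt .
\]
By Lemma~\ref{lem:dyn} and \eqref{eq:ref}, $\langle V(\bM)-h\cdot\bM\rangle_0\to V(m)-h\cdot m$. Since $R_\eps(0)=R(0)$, we have $\|\Gamma_2\|\le\frac12\sqrt{d\Tr R(0)}+o(1)$. The only term of $K_t$ which fails to commute with $D$ is $\lambda\Gamma_2$, and $\|[D,\chi^a]\|\le\max_\omega\|D_\omega\|\,\|\chi^a\|$. Hence
\[
|\langle D\rangle_0-\langle D\rangle_{-T}|\le C\eps^2\int_{-\infty}^0\lambda(t)\,dt\le C\eps .
\]

We turn to $\mathcal W_N$. Let $z=it$, cut the contour at time $t$, and put $\lambda_2=\lambda$. Formula \eqref{eq:wick}, Gaussian integration by parts and Lemma~\ref{lem:dyn} give, up to errors $o(1)$ uniform in $t$,
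\[
\langle\Gamma_\ell\rangle_t=\frac14\int\lambda_\ell(z')\,\Sigma_\ell(z,z')\cdot G^\circ(z,z')\,dz',\qquad\frac1N\langle H_J\rangle_t=\frac14\int\lambda(z')\,\xi(G^\circ(z,z'))\,dz'.
\]
By \eqref{eq:decay} and the integrability of $\lambda$, we may replace $\Sigma_1,\Sigma_2,G^\circ$ by $\Sigma,R_\eps,G$. The horizontal leg appears only for $\ell=1$, and its contribution $O(e^{-(t+T)})$ disappears from $\mathcal W_N$ in the limit. Define
\[
F_1=\Sigma\cdot G,\qquad F_2=\xi(G),\qquad\varphi_\ell(u)=\tfrac i4\big(F_\ell(iu)-F_\ell(-iu)\big).
\]
Then $\varphi_1(u)=O(e^{-u})$, and $\varphi_2$ is integrable by Lemma~\ref{lem:smooth}. Adding the two vertical legs and using $\xi'(G)\cdot G=q\,\xi(G)$, we find
\[
\lim_{N\to\infty}\mathcal W_N=\int_0^\infty\Big(b_1(u)\varphi_1(u)+b_2(u)\big[\cosh(\eps u)\varphi_1(u)-(q-1)\varphi_2(u)\big]\Big)du,
\]
where $b_\ell(u)=\int_{-\infty}^0\dot\lambda_\ell(t)\lambda_\ell(t-u)\,dt$. We have $|b_\ell|\le1$, and rescaling $t$ shows that $b_1\to-\frac12$ and $b_2\to\frac12$ as $\eps\to0$. The terms with $\varphi_1$ thus cancel in this limit. Finally, $F_2(-iu)=F_2(1+iu)$, and $F_2(\tau+iu)\to0$ as $u\to\infty$ by the Riemann--Lebesgue lemma. Cauchy's theorem on the half-strip yields
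\[
\lim_{\eps\to0}\lim_{N\to\infty}\mathcal W_N=-\frac{q-1}2\int_0^\infty\varphi_2(u)\,du=-\frac{q-1}8\int_0^1\xi(G(\tau))\,d\tau .
\]
Inserting these limits into \eqref{eq:second} gives \eqref{eq:lower}.
\end{proof}

\subsection{Factorization by Random Perturbations}\label{sec:fluc}

For the upper bound we work on the contour $[0,1]$. Fix $\eta>0$ and put $\bar p:=\limsup_N\frac1N\log\E\tr e^{H_N}$, which is finite by \eqref{eq:add}. Choose thermal baths with two-point functions $R_n\to\eta W$, such that $L_\omega=l_\omega\one$ with $l_\omega>0$ and the frequencies include $1,\dots,n$. Let $\eps_n:=\min(\frac12,\min_\omega l_\omega)^n$. Then
\begin{equation}\label{eq:fast}
\eps_n^s/\min_\omega l_\omega\to0\qquad\text{for every }s>0 .
\end{equation}
Let $x_1,\dots,x_L$ be all products $i\phi\phi'$ of two distinct Majorana generators of a site and its bath, and let $X_1,\dots,X_L$ be their averages over the sites. For a real linear combination $Y$ of the $x_\alpha$, set
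\[
\mathcal H_N:=H_N+\sum_j[B+\Gamma+Y]_j .
\]
Let $\mathcal H_N'$ be the same operator with $\kappa_{N+1}$ in place of $\kappa_N$. We write $Z_N=\E\tr e^{\mathcal H_N}$ and $Z_N'=\E\tr e^{\mathcal H'_N}$. In this and the next subsection, $\langle\cdot\rangle$ refers to $\mathcal H_N'$, and $\mathring X=X-\langle X\rangle$.

The next proposition adapts the fluctuation bound of \cite{Ma25}. The perturbation must now be chosen so that the increment of the free energy is large at the same time.

\begin{proposition}\label{prop:fluc}
For every $n$ there are $N\ge1/\eps_n$ and $Y$ with $\|Y\|\le\eps_n$ such that
\[
\log\frac{Z_{N+1}}{Z_N}\ge\bar p-2\eps_n,\qquad\sum_{\alpha=1}^L\langle\mathring X_\alpha^2\rangle\le\eps_n .
\]
\end{proposition}

\begin{proof}
Constants may depend on $n$. Take $Y=s\sum_\alpha\gamma_\alpha x_\alpha$, with $s=\eps_n/L$ and $\gamma$ uniform on $[-1,1]^L$. By Duhamel's formula,
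\[
v_N:=\sum_\alpha\int_0^1\langle\mathring X_\alpha(\tau)\mathring X_\alpha(0)\rangle\,d\tau=\frac1{(sN)^2}\,\Delta_\gamma\log Z_N'\ \ge0 .
\]
Since $|\partial_{\gamma_\alpha}\log Z'_N|\le sN$, integration over the cube gives $\E_\gamma v_N\le L/(sN)$. The operator $\Gamma$ has mean zero when the baths are decoupled. The Peierls--Bogoliubov inequality thus gives $\log Z_N\ge\log\E\tr e^{H_N}-N\eps_n$, and telescoping in $N$ shows that
\[
\limsup_{N\to\infty}\E_\gamma\Big[\log\frac{Z_{N+1}}{Z_N}-\sqrt N\,v_N\Big]\ge\bar p-\eps_n .
\]
By \eqref{eq:add}, $Z_{N+1}\le CZ_N'\le CZ_N$. Hence there are arbitrarily large $N$, and corresponding $\gamma$, for which the first claim holds and $v_N\le C/\sqrt N$.

To pass from $v_N$ to the variances we use Harris's inequality \cite{Ha67},
\[
\langle\mathring X^2\rangle\le\int_0^1\langle\mathring X(\tau)\mathring X(0)\rangle\,d\tau+\frac1{12}\langle[X,[X,\mathcal H'_N]]\rangle .
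\]
It follows from $\frac x2\coth\frac x2\le1+\frac{x^2}{12}$ in an eigenbasis of $\mathcal H_N'$, followed by the average over $J$. The deterministic part of the double commutator has norm $O(1/N)$. The random part has $O(N^q)$ terms $\kappa_{N+1}J_{I,\mathbf a}[X,[X,\Psi_I^{\mathbf a}]]$. After Gaussian integration by parts, each has average $O(\kappa_N^2N^{-2})$, so their sum is also $O(1/N)$. The second claim follows for large $N$.
\end{proof}

We fix these choices and let $n\to\infty$. The use of bath modes in the next proof follows the idea of \cite{He26}.

\begin{lemma}\label{lem:factor}
An ordered average of a fixed number of bounded operators tends to zero if it contains $\mathring X_\alpha$ as the last factor at a time at which it is followed by a gap of fixed positive length. Moreover, along a subsequence there is $G\in\cC$ such that, for all $k$ and all times with $\tau_j\ne\tau_j'$,
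\begin{equation}\label{eq:factor}
\Big\langle\prod_{j=1}^k\psi_j^{a_j}(\tau_j)\psi_j^{b_j}(\tau_j')\Big\rangle\to\prod_{j=1}^kG_{a_jb_j}(\tau_j,\tau_j').
\end{equation}
\end{lemma}

\begin{proof}
Put $\varrho=e^{\mathcal H'_N}/Z_N'$. An average of the first kind contains the factor $\mathring X_\alpha\varrho^s$ for a fixed $s\in(0,\frac12]$. The Araki--Lieb--Thirring inequality $\tr(BAB)^t\le\tr B^tA^tB^t$, valid for $A,B\ge0$ and $t\ge1$ \cite{Ar90}, gives
\[
\E\tr|\mathring X_\alpha\varrho^s|^{1/s}\le\E\tr\big(\varrho\,|\mathring X_\alpha|^{1/s}\big)\le2^{1/s}\eps_n .
\]
By H\"older's inequality the average is $O(\eps_n^s)$.

Now let $\cO$ be the product over $j=2,\dots,k$ in \eqref{eq:factor}. The function $\langle\psi_1^a(\tau')\psi_1^b(\tau)\cO\rangle$ is Lipschitz on $\{\tau'>\tau\}$ and on $\{\tau'<\tau\}$, uniformly in $n$. Indeed, it is continuous across the times in $\cO$, and a derivative inserts $[\psi_1,\mathcal H_N']$. The deterministic part of this commutator is bounded, and the random part is bounded by \eqref{eq:ibp}. For $\cO=\one$ the function is a kernel, by the spectral theorem. We pass to a subsequence along which it converges to some $G\in\cC$.

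By induction on $k$, it suffices to show that
\[
u_n(\tau',\tau):=\langle\psi_1^a(\tau')\psi_1^b(\tau)\cO\rangle-\langle\psi_1^a(\tau')\psi_1^b(\tau)\rangle\langle\cO\rangle
\]
tends to zero. We extend $u_n$ antiperiodically in $\tau'$. Fix an integer $\omega\ge1$ and a time $\tau\in(0,1)$ not occurring in $\cO$, and let $f=f_\omega^a$ be the corresponding bath mode of site 1. The product $f\psi_1^b$ is a combination of two of the $x_\alpha$. The sites are exchangeable in law, so we may replace it by its site average at a cost $O(k/N)$. The first part then gives
\[
\langle f(\tau)\psi_1^b(\tau)\cO\rangle-\langle f(\tau)\psi_1^b(\tau)\rangle\langle\cO\rangle=O(\eps_n^s).
\]
Removing $Y$ at site 1 changes all averages by $O(\eps_n)$, so \eqref{eq:wick} applies with this error. It turns the last display into
\[
\frac{l_\omega}{1+e^\omega}\int_0^1e^{\omega t}u_n(\tau-t,\tau)\,dt=O(\eps_n^s).
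\]
By \eqref{eq:fast}, every uniform limit point $u$ of the $u_n$ satisfies $\int_0^1e^{\omega t}u(\tau-t,\tau)dt=0$ for all integers $\omega\ge1$. These exponentials span a dense subspace of $C[0,1]$. Thus $u(\cdot,\tau)=0$ for all but finitely many $\tau$, and by continuity for all $\tau$.
\end{proof}

\subsection{Upper Bound via a Cavity Step}\label{sec:upper}

We evaluate the increment in Proposition~\ref{prop:fluc} in the manner of Aizenman, Sims and Starr \cite{ASS03}. For one flavor, the replacement of the cavity field by a free bath also appears in \cite{SZ26}.

\begin{proposition}\label{prop:upper}
For every $\eta>0$ there is $(h,\Sigma)\in\cS_\eta$ with $\bar p\le\cA_V(h,\Sigma)$.
\end{proposition}

\begin{proof}
Take $G$ from Lemma~\ref{lem:factor} and define $m=(iG_{ab}(0))_{a<b}$, $h=\nabla V(m)$ and $\Sigma=\xi'(G)+\eta W$. Note that $\langle\bM\rangle\to m$. Label the additional site by $0$. Adding it changes the mean-field term by $V(\bM)+\nabla V(\bM)\cdot(\bs_0-\bM)+O(1/N)$. Hence
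\[
\mathcal H_{N+1}=\mathcal H'_N+[h\cdot\bs+B+\Gamma]_0+V(m)-h\cdot m+\frac i2\sum_a\psi_0^a\hat\chi_0^a+E .
\]
Up to $o(1)$ in norm, $E$ is a finite sum of products of components of $\bs_0$ and $\bM$, each ending in a component of $\mathring\bM$.

Expand $Z_{N+1}/Z_N'$ in a Dyson series in the last two terms and average over the new couplings. This pairs the fields $\hat\chi_0$ and replaces each pair by \eqref{eq:contract}. The term with $k$ pairs and $k'$ factors $E$ is bounded by $C^{k+k'}/(k!\,k'!)$, uniformly in $n$. Each term splits into ordered averages over site 0 and over the old sites. For $k'\ge1$ it tends to zero by the first part of Lemma~\ref{lem:factor}. For $k'=0$, repeated old sites contribute $O(1/N)$, and \eqref{eq:factor} replaces every $\hat\Xi$ by $\xi'(G)$.

Compare this with site 0 coupled instead to a further thermal bath, with two-point function $\Xi_n\to\xi'(G)$. By Wick's rule, its Dyson series is the same, with $\Xi_n$ for every pair. Lemma~\ref{lem:bath} and dominated convergence give
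\[
\log\frac{Z_{N+1}}{Z_N'}\to V(m)-h\cdot m+\Lambda(h,\Sigma).
\]
The same expansion applies with two further fields inserted. In the system $\mathcal H_{N+1}$, it shows that the two-point function of site 0 tends to $\cG(h,\Sigma)$ and that the one of site 1 tends to $G$. The two are equal by exchangeability. Thus $G=\cG(h,\Sigma)$ and $(h,\Sigma)\in\cS_\eta$.

Finally, $\mathcal H_N$ has the law of $\mathcal H'_N$ plus an independent interaction with squared prefactor $\kappa_N^2-\kappa_{N+1}^2\sim\frac{q-1}N\kappa_N^2$. Expanding in this term gives
\[
\log\frac{Z_N}{Z'_N}\to\frac12\cdot\frac{q-1}4\int_0^1\!\!\int_0^1\xi(G(\tau,\tau'))\,d\tau\,d\tau'=\frac{q-1}8\int_0^1\xi(G(\tau))\,d\tau .
\]
Therefore $\log(Z_{N+1}/Z_N)\to\cA_V(h,\Sigma)$, and Proposition~\ref{prop:fluc} yields the claim.
\end{proof}

\subsection{Conclusion}\label{sec:con}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
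The kernel $\eta W$ is regular and $\Tr W(0)=\pi d$. Propositions~\ref{prop:lower} and~\ref{prop:upper} give
\[
\bar p\le\max_{\cS_\eta}\cA_V\le\liminf_{N\to\infty}\E p_N+d\sqrt\eta .
\]
Since $\limsup\E p_N\le\bar p$, both averaged pressures converge to \eqref{eq:main}. Lemma~\ref{lem:self} gives almost sure and $L^1$ convergence. By Lemma~\ref{lem:kernel}, maximizers have a limit point in $\cS_0$ as $\eta\downarrow0$, and its action is $p(Q,V)$.
\end{proof}

\section{Proof of Theorems~\ref{thm:zero} and~\ref{thm:complex}}\label{sec:complex}

We first bring \eqref{eq:complex} into the form \eqref{eq:HJ}. A self-adjoint Gaussian series $H=\sum_kg_kA_k$ in dimension $\mathsf d$ satisfies \cite{Tr12}
\begin{equation}\label{eq:tropp}
\mathbb P(\|H\|\ge x)\le2\mathsf d\exp\big(-x^2/(2\|\E H^2\|)\big).
\end{equation}
There are $O(N^{q-1})$ terms with $A\cap B\ne\emptyset$, so their sum has norm $O(\sqrt N)$ almost surely. We drop them from $H^c$. What remains is \eqref{eq:HJ} with $d=2$. Let $e=(1,-i)^T/\sqrt2$. Then $Q$ is a multiple of the projection onto the span of the tensor products with $r$ factors $e$ and $r$ factors $\bar e$, and
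\[
\xi(X)=\frac{4\beta^2}r\Big(\frac{e^*Xe}2\cdot\frac{\bar e^*X\bar e}2\Big)^r .
\]
Both $\xi'(X)$ and $A_h$ are diagonal in the basis $e,\bar e$. So the pairs with $\Sigma=\xi'(\cG(h,\Sigma))$ correspond exactly to the solutions $(\mu,g)$, through $\mu=2h$, $g=\frac12e^*Ge$ and $s=\frac12e^*\Sigma e$. Under this correspondence,
\begin{equation}\label{eq:dict}
\bM=2\mathcal N/N-1,\qquad m=2g(1)-1,\qquad\cA_V(h,\Sigma)=V(m)-\tfrac\mu2m+\mathfrak a(\mu,g).
\end{equation}

\subsection{Removing the Broadening}

A degenerate solution might disappear when $\eta W$ is added. We prevent this by weakening the interaction slightly and adjusting the bath in finitely many directions. Together with Theorem~\ref{thm:main}, the next result proves Theorem~\ref{thm:zero}.

\begin{proposition}\label{prop:all}
Let $Q$ be as in Theorem~\ref{thm:zero}. If $\Sigma_*\in\cC$ and $\Sigma_*=\xi'(\cG(h,\Sigma_*))$, then $p(Q,V)\ge\cA_V(h,\Sigma_*)$ for every $V$.
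\end{proposition}

Let $\mathcal E$ be the real Banach space of continuous Hermitian matrix functions on $[0,1]$ with $F(1-\tau)=F(\tau)^T$. For the complex model we also require $F$ to be diagonal in $e,\bar e$, so that $F\mapsto e^*Fe$ identifies $\mathcal E$ with $C[0,1]$.

\begin{lemma}\label{lem:dense}
The span $\mathcal T$ of $\{F\in\cC\cap\mathcal E:\Sigma_*-F\in\cC\}$ is dense in $\mathcal E$.
\end{lemma}

\begin{proof}
Let $G_*=\cG(h,\Sigma_*)$ have spectral measure $\nu$, and suppose first that $Q\ge c\one$ with $c>0$. Applying Lemma~\ref{lem:kernel} to $Q-c\one$ gives $\sigma_*\ge\sigma_0\one$, where $\sigma_0\neq0$ is the spectral measure of $c(\Tr G_*)^{q-1}$. This measure has the same null sets as the $(q-1)$-fold convolution of the symmetric measure $\Tr\nu$. If $\nu$ had an atom at $\omega$, then so would $\sigma_0$, because $q-1$ is odd. But then \eqref{eq:dyson} would give $\|S_\nu(\omega+iy)\|\le Cy$, a contradiction. Thus $\nu$ and $\sigma_0$ have no atoms, and the support of $\sigma_0$ has an accumulation point.

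For $\omega$ in this support and Hermitian $X$, the closure of $\mathcal T$ contains $e^{\omega\tau}X+e^{\omega(1-\tau)}X^T$. These exponentials span a dense subspace of $C[0,1]$, since a measure annihilating them has an entire Laplace transform with accumulating zeros. This proves the claim.

For the complex model, the same argument applies to the scalar measure $e^*\sigma_*e$. It has the same null sets as the convolution of $r$ copies of $e^*\nu e$ with $r-1$ reflected copies, and Dyson's equation is scalar.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:all}]
Put $\Phi(\Sigma)=\xi'(\cG(h,\Sigma))$, and consider $\Sigma\in\cC\cap\mathcal E$ with $\|\Sigma-\Sigma_*\|\le1$. The functions $\cG(h,\Sigma)$ are uniformly Lipschitz, by the moment identity in Lemma~\ref{lem:kernel}. Formula \eqref{eq:resolvent} extends to all kernels by continuity. It shows that both the norm and the Lipschitz constant of $\Phi(\Sigma)-\Sigma_*$ are at most $C\|\Sigma-\Sigma_*\|$. Take a fine piecewise linear interpolation and move its range into $\mathcal T$ by Lemma~\ref{lem:dense}. This gives a bounded linear map $P:\mathcal E\to\mathcal T$ of finite rank with
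\[
\|(1-P)(\Phi(\Sigma)-\Sigma_*)\|\le\tfrac12\|\Sigma-\Sigma_*\| .
\]
Fix $\theta\in(0,1)$ and let $\mathcal B=\{\Sigma\in\cC\cap\mathcal E:\|\Sigma-\Sigma_*\|\le\delta\}$. If $\delta\le\theta$ is small enough, the definition of $\mathcal T$ ensures that
\[
R(\Sigma):=\theta\Sigma_*-(1-\theta)P(\Phi(\Sigma)-\Sigma_*)\in\cC\qquad\text{for all }\Sigma\in\mathcal B .
\]
Moreover, $\|(1-\theta)\Phi(\Sigma)+R(\Sigma)-\Sigma_*\|\le\delta/2$. Now restrict the spectral measure of $R(\Sigma)$ to a large symmetric interval, convolve it with a narrow even bump function, and add a small multiple of $W$. The result $\tilde R(\Sigma)$ is regular. All $R(\Sigma)$ lie in a bounded subset of a finite-dimensional space, so we can achieve $\|\tilde R-R\|\le\delta/2$ on $\mathcal B$.

Then $(1-\theta)\Phi+\tilde R$ is a continuous map of $\mathcal B$ into itself with precompact range. By Schauder's theorem it has a fixed point $\Sigma$. Proposition~\ref{prop:lower} applies to $\Sigma$ with covariance $(1-\theta)Q$, and $\|\tilde R(\Sigma)\|\le C\theta$. Since $p(Q,V)\ge p((1-\theta)Q,V)$ by \eqref{eq:add}, the claim follows as $\theta\to0$.
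\end{proof}

\subsection{Fixed Filling and the Phase Transition}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
The first part is Theorem~\ref{thm:zero} with $V(m)=\mu m/2$, by \eqref{eq:dict}. For the other parts we need a bound on each sector. On $\{\mathcal N=k\}$ we have $\E(H^c)^2\le\E|J_{AB}|^2\binom Nr\binom kr\le N\beta^2(k/N)^r/2$. Let $I$ be the binary entropy. By \eqref{eq:tropp}, almost surely and uniformly in $k$,
\begin{equation}\label{eq:sector}
\frac1N\|H^c\one_{\mathcal N=k}\|\le\beta\,b(k/N)+o(1),\qquad b(\rho):=\sqrt{\rho^rI(\rho)} .
\end{equation}

\emph{Fixed filling.} Put $z_k=\tr(\one_{\mathcal N=k}e^{H^c})$. One checks on each monomial that $\sum_jc_j[H^c,c_j^*]=-rH^c$. For a normalized eigenvector $v$ with $k$ particles and eigenvalue $E$, Jensen's inequality therefore gives
\[
\sum_j\langle c_j^*v,e^{H^c}c_j^*v\rangle\ge(N-k)\,e^{E-rE/(N-k)} .
\]
Summing over $v$ yields $(k+1)z_{k+1}\ge(N-k)e^{-r\|H^c\|/(N-k)}z_k$. Exchanging particles and holes gives a reverse bound. With \eqref{eq:sector}, the functions $k/N\mapsto\frac1N\log z_k$ are uniformly bounded, and uniformly Lipschitz on compact subsets of $(0,1)$.

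Following \cite{Ma25}, we impose the constraint by the penalty $V_\alpha(m)=-\alpha(m-2\rho+1)^2$. Up to $o(1)$, its pressure is $\max_k[\frac1N\log z_k+V_\alpha(2k/N-1)]$. This is within $O(\alpha^{-1/2})+o(1)$ of $\frac1N\log z_{k_N}$. Hence $\frac1N\log z_{k_N}$ converges to $p_\rho:=\lim_{\alpha\to\infty}p(Q,V_\alpha)$.

Write $\cA_0$ for the action with $V=0$. By Proposition~\ref{prop:all}, every solution with filling $\rho$ has $\cA_0\le p_\rho$. Conversely, take maximizers for $V_\alpha$. Their values of $\cA_0$ lie between $p(Q,V_\alpha)$ and $p(Q,0)$, so the penalty stays bounded and their fillings tend to $\rho$. Their chemical potentials are bounded as well. Indeed, $e^*\nu e$ has mean $\mu$ and bounded variance, so the filling would approach $0$ or $1$ if $|\mu|\to\infty$. A limit point is thus a solution with filling $\rho$ and $\cA_0\ge p_\rho$. By \eqref{eq:dict}, this proves the second part.

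\emph{The transition.} The function $p$ is convex, and it is even by particle-hole symmetry. Put $\tilde p(\mu)=p(\mu)+\log2+\mu/2$, which is the limit of $\frac1N\log\Tr e^{H^c+\mu\mathcal N}$. The empty state gives $\tilde p\ge0$.

Consider the Majorana model with $d=1$ and $Q=2^{2-q}\beta^2$. Its largest eigenvalue divided by $N$ tends to $\beta e_q$ for a constant $e_q>0$ \cite[Theorem~1.3]{He26}. Its pressure is therefore at least $\beta e_q-\frac12\log2$. By Theorem~\ref{thm:main}, this pressure is the action of a solution $G$. Then $g=G/2$ solves the complex equations at $\mu=0$, with twice that action. The first part gives $\tilde p(0)\ge2\beta e_q$, and hence $\tilde p(\mu)\ge2\beta e_q+\mu/2$. Combining our two lower bounds with weights $1-2\rho$ and $2\rho$, we obtain
\begin{equation}\label{eq:low}
\tilde p(\mu)\ge4\beta e_q\rho+\mu\rho\qquad\text{for all }\mu\in\rr,\ 0\le\rho\le\tfrac12 .
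\end{equation}
On the other hand, suppose $\tilde p'(\mu)=\rho$ exists. By Chernoff's bound, sectors with filling away from $\rho$ are exponentially negligible, so \eqref{eq:sector} gives
\begin{equation}\label{eq:up}
\tilde p(\mu)\le\log2+\beta b(\rho)+\mu\rho .
\end{equation}
Since $r\ge2$, we have $b(\rho)=o(\rho)$ as $\rho\to0$. Choose $\rho_q<\frac12$ with $b(\rho)\le2e_q\rho$ on $[0,\rho_q]$, and put $C_q=\log2/(2e_q)$. By \eqref{eq:low} and \eqref{eq:up}, $\tilde p'$ takes no value in $(C_q/\beta,\rho_q]$. As $\tilde p'$ increases from $0$ to $1$, it jumps across this interval at some point $-\mu_c\le0$ once $\beta>C_q/\rho_q$. If $\mu_c=0$, then letting $\mu\uparrow0$ in \eqref{eq:up} gives $2\beta e_q\le2\log2$, which contradicts $\beta>2C_q$.

Finally, Proposition~\ref{prop:all} with linear $V$ shows that the filling of any maximizer at $\mu$ is a subgradient of $\tilde p$ at $\mu$. Limit points of maximizers from the two sides of $-\mu_c$ are therefore maximizers with different fillings.
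\end{proof}

\appendix

\section{Supplementary Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
We have $\Tr\Sigma(0)=\Tr\sigma(\rr)$ and
\[
\Tr\Sigma(0)-\Tr\Sigma(\tau)=\int\Big(1-\frac{\cosh(\omega(\tau-1/2))}{\cosh(\omega/2)}\Big)\Tr\sigma(d\omega).
\]
So a uniformly convergent sequence of kernels has tight spectral measures. A kernel determines its measure, and the integrand in \eqref{eq:kernel} is bounded and continuous. This gives closedness and the statements on convergence.

Kernels are exactly the Laplace transforms of positive semidefinite measures which are finite on $[0,1]$ and obey $\Sigma(1-z)=\Sigma(z)^T$. The multilinear form of $\xi'$ maps positive semidefinite $X_2,\dots,X_q$ to the Gram matrix $\E\langle J_{a\,\cdot},(X_2\otimes\dots\otimes X_q)J_{b\,\cdot}\rangle$, and $\xi'(X^T)=\xi'(X)^T$. Hence $\xi'(\cC)\subset\cC$.

The right side of \eqref{eq:dyson} is the negative of a matrix Herglotz function. This defines $\nu$, and the expansion at $\zeta=i\infty$ gives its mass $\one$, its mean $A_h$ and its second moment. Convergence of Stieltjes transforms gives continuity of $\cG$. As $\Tr A_h=0$, the terms of $\Lambda$ are $O(n^{-2})$ locally uniformly, so $\Lambda$ is continuous. On $\cS_\eta$ the entries of $G$ are bounded by one, so $h$ and $\sigma(\rr)$ are bounded. The second moment then makes $G$ uniformly Lipschitz, and compactness follows from the Arzel\`a--Ascoli theorem.
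\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bath}]
A thermal bath has spectral masses $L_\omega L_\omega^*$ at $\omega$ and their transposes at $-\omega$. Such measures are weakly dense. In Majorana generators, $K=\frac14\sum_{k,l}A_{kl}\phi^k\phi^l+\text{const}$ with
\[
A=\begin{pmatrix}A_h&iv^T\\-iv&A_B\end{pmatrix},\qquad v^T(\zeta-A_B)^{-1}v=S_\sigma(\zeta).
\]
Diagonalizing $A$ shows that the two-point function of all generators is $2e^{zA}(1+e^A)^{-1}$. The identity $\cosh(x/2)=\prod_{n\ge0}(1+x^2/\omega_n^2)$ gives
\[
\frac{\tr e^K}{\tr e^B}=\prod_{n\ge0}\frac{\det(\one-A/(i\omega_n))}{\det(\one-A_B/(i\omega_n))}.
\]
Schur complements now yield $\cG$ and $\Lambda$. For the second part, choose $L_\omega$ with $2L_\omega L_\omega^*=\vartheta(\{\omega\})+\vartheta(\{-\omega\})^T$ and put $P=\frac12L_\omega^{-1}\vartheta(\{\omega\})(L_\omega^*)^{-1}$. The hypothesis says $e^{\omega-\delta}P\le\one-P\le e^{\omega+\delta}P$, so $D_\omega=\log(P^{-1}-\one)-\omega$ has norm at most $\delta$.
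\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:wick}]
Expand in $\lambda\Gamma=-\frac i2\lambda\sum_b\chi^b\psi^b$ and apply Wick's rule to the free bath. The operator $\phi(z)$ is paired with one vertex, and the other vertices sum up to the full average. This is \eqref{eq:wick}. For one site, $[\psi^a,K]=(A_h\psi)^a+i\sum_\ell\lambda_\ell\chi_\ell^a$. Together with \eqref{eq:wick} and the anticommutation relations, this gives $(\partial_z-A_h-\frac12\Theta)G=2$ as an identity of operators on antiperiodic functions on the contour. Both $G$ and the operator in parentheses are antisymmetric, so the identity also holds with the factors reversed. Now \eqref{eq:resolvent} is the resolvent identity.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:self}]
Fix the first $q-1$ factors of $\Psi_I^{\mathbf a}$. The operators obtained by varying the last factor anticommute and square to one. In any state, the squares of their expectations thus sum to at most one. Since $\kappa_N^2(dN)^{q-1}\le C$, the function $Np_N$ is $C$-Lipschitz in the underlying standard Gaussians. Gaussian concentration gives the first two claims. The lower bound in \eqref{eq:add} is Jensen's inequality. For the upper bound, replace $g_k$ by $\sqrt t\,g_k$. By integration by parts, the derivative in $t$ is $\frac12\sum_k\int_0^1\langle A_k(\tau)A_k(0)\rangle d\tau\le\frac12\sum_k\|A_k\|^2$.
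\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Since $\sigma\ge\eta w\one$, we have $-\operatorname{Im}S_\sigma(\omega+iy)\ge cw(\omega)\one$ for $0<y\le1$. By \eqref{eq:dyson}, $\nu$ has a density bounded by $C(1+\omega^2)$. Its second moment is finite, so this density is square integrable. Hence $G$ is square integrable on both boundary lines of the strip. As $G$ is bounded and $q-1\ge2$, $\xi'(G)$ is integrable on them. The Fourier transform of $\sigma$ is $\frac12(\Sigma(it)+\Sigma(1+it))$, and the contribution of the regular kernel $R$ is integrable too. Thus $\sigma$ has an integrable Fourier transform.

Let $g_n$ be the centered Gaussian density of variance $1/n$. Put $\sigma_n=\sigma*g_n$ and $\sigma_\infty=\sigma$. The Fourier transforms converge in $L^1$. So the densities $\sigma_n$ and the functions $S_{\sigma_n}$ are uniformly bounded and converge uniformly, the latter on the closed upper half-plane. Also $\sigma_n\ge cw\one$ uniformly in $n$. On the real axis, \eqref{eq:dyson} now gives
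\[
\|S_{\nu_n}(\omega)\|^2\le Cw(\omega),\qquad\nu_n=S_{\nu_n}\sigma_nS_{\nu_n}^*\qquad(n\le\infty),
\]
and $\nu_n\to\nu$ uniformly and in $L^1$. This proves the second property.

Let $\varsigma_n$ be the spectral density of $\xi'(G_n)$. It is a finite sum of $(q-1)$-fold convolutions of entries of $\nu_n$, multiplied by bounded weights. We use $w^k*w^k\le Cw^k$ for $k=1,2$. From $\|\nu\|\le Cw$ we first get $\|\varsigma_\infty\|\le Cw$, and hence $\|\sigma_n\|\le Cw$ for all $n\le\infty$. The last display then improves this to $\|\nu_n\|\le Cw^2$ and $\|\varsigma_n\|\le Cw^2$. Moreover, $\varsigma_n\to\varsigma_\infty$ uniformly. Consequently $\varsigma_\infty*g_n-\varsigma_n$ is $O(w^2)$ and tends to zero uniformly, so it is $o(1)\,w$. For large $n$,
\[
\sigma_n-\varsigma_n\ge\eta\,(w*g_n)\one+(\varsigma_\infty*g_n-\varsigma_n)\ge cw\one ,
\]
which is the third property. The first follows from $\|\sigma\|\le Cw$ and $|g_n(x+iy)|=e^{ny^2/2}g_n(x)$.
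\end{proof}

\end{document}
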